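# Timed Histories for the Soundness of Sized Types with Usages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baillot, Ghyselen and Kobayashi introduced a type system, combining sized types with timed usages, that bounds the parallel complexity (span) of π-calculus processes. Their soundness proof goes through subject reduction and rests on a long series of syntactic lemmas. We give a short proof of the same theorem. We interpret a usage as a set of finite multisets of timed events. Subusage then becomes set inclusion, and reliability yields a safety property inherited by subsets. A running process is described by subderivations of its original typing derivation, so no new derivation is ever built. We obtain both the upper and the lower bound, for the full system.

## 1 Introduction

Types are a standard tool for bounding the running time of programs. For concurrent programs a natural measure is the *span*, the time taken when processors are never in short supply. Baillot and Ghyselen [1] bounded the span of π-calculus processes with sized types. Baillot, Ghyselen and Kobayashi [2] then reached patterns such as semaphores by adding *usages* [14, 10], small processes that describe how and when a channel is used. Their main theorem says that a process typed with the interval $[I,J]$ has a span between $I$ and $J$.

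The proof in [2] is by subject reduction. It first shows that the subusage relation is a simulation, which requires normalising subusage derivations and classifying them into seven forms. It also shows that delays preserve reliability. Five lemmas then transform typing derivations: weakening, strengthening, substitution of indices, substitution of values, and invariance under structural congruence. With these, each reduct is retyped.

In this paper we remove these steps by two changes. First, we give usages a meaning. A usage denotes the set of timed histories that it allows, and an action whose timing assumption fails may be followed by anything, including an error mark. Each subusage rule is then an inclusion of sets that can be checked on its own. Second, we do not retype reducts. Each running thread keeps a subderivation of the original derivation, together with values for its variables and indices. The invariant says that these threads together allow no history in which all actions are paired and an error occurs.

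**Contributions.** (i) We give a model of timed usages and establish the four properties of it that soundness requires (Lemmas 8–11). (ii) We derive from it the soundness theorem of [2] (Theorem 16), including servers, index polymorphism, infinite bounds and open processes. Only definitions are taken from [2]. Its subject reduction theorem is neither used nor reproved.

**Paper outline.** Sections 2 and 3 recall the calculus and the type system. Section 4 presents the model, and Section 5 proves soundness and gives examples. Section 6 covers related work. Appendix A contains in full the three proofs postponed from the main text.

## 2 The Pi-calculus and its Span

### 2.1 Syntax and Semantics

A variable $v$ is an integer variable $x$ or a channel name $a,b,c$. Expressions, (annotated) processes and guarded processes are given by
$$e ::= v \;\big|\; \mathtt{0} \;\big|\; \mathtt{s}(e) \qquad\qquad P,Q ::= 0 \;\big|\; (P\mid Q) \;\big|\; (\nu a)P \;\big|\; m:P \;\big|\; G$$
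$$G ::= a(\tilde v).P \;\big|\; {!a(\tilde v).P} \;\big|\; \overline a\langle\tilde e\rangle.P \;\big|\; \mathtt{tick}.P \;\big|\; \mathtt{match}\ e\ \{\mathtt 0\mapsto P;\ \mathtt s(x)\mapsto Q\}.$$
In $m:P$, the number $m\in\mathbb N$ records elapsed time. Bound variables may be renamed, and substitution avoids capture. The relation $\equiv$ is the least congruence for which $\mid$ is associative and commutative with unit $0$, and
$$(\nu a)(\nu b)P\equiv(\nu b)(\nu a)P \qquad (\nu a)(P\mid Q)\equiv(\nu a)P\mid Q\quad(a\text{ not free in }Q)$$
$$0:P\equiv P \qquad m:(n:P)\equiv(m+n):P$$
$$m:(P\mid Q)\equiv(m:P)\mid(m:Q)\qquad m:(\nu a)P\equiv(\nu a)(m:P).$$

Write $r\vee r'$ for $\max(r,r')$. The *basic reductions* $L\leadsto R$ are
$$\begin{aligned}
t:\mathtt{tick}.P &\;\leadsto\; (t+1):P\\
t:\mathtt{match}\ \mathtt 0\ \{\mathtt 0\mapsto P;\ \mathtt s(x)\mapsto Q\} &\;\leadsto\; t:P\\
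t:\mathtt{match}\ \mathtt s(e)\ \{\mathtt 0\mapsto P;\ \mathtt s(x)\mapsto Q\} &\;\leadsto\; t:Q[x:=e]\\
(r:a(\tilde v).P)\mid(r':\overline a\langle\tilde e\rangle.Q) &\;\leadsto\; (r\vee r'):(P[\tilde v:=\tilde e]\mid Q)\\
(r:{!a(\tilde v).P})\mid(r':\overline a\langle\tilde e\rangle.Q) &\;\leadsto\; (r:{!a(\tilde v).P})\mid (r\vee r'):(P[\tilde v:=\tilde e]\mid Q).
\end{aligned}$$
Reduction $\Rightarrow$ is their closure under parallel composition, restriction, annotation and $\equiv$. In [2] the first three rules appear without the annotation $t$. This generates the same relation.

### 2.2 Parallel Complexity and Threads

**Definition 1 (Span).** The *local complexity* is defined by $\mathcal C(0)=\mathcal C(G)=0$ and
$$\mathcal C(m:P)=m+\mathcal C(P)\qquad \mathcal C(P\mid Q)=\mathcal C(P)\vee\mathcal C(Q)\qquad \mathcal C((\nu a)P)=\mathcal C(P).$$
The *span* of $P$ is $\mathrm{span}(P)=\sup\{\mathcal C(Q): P\Rightarrow^* Q\}\in\mathbb N\cup\{\infty\}$.

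**Example 2 (Semaphore [2]).** Put two copies of $\mathtt{tick}.a().\mathtt{tick}.\overline a\langle\rangle$ in parallel with $\overline a\langle\rangle$. The first ticks overlap and the second ones cannot, so the span is 3.

A *thread* is a process $t:G$. We identify threads that differ only by replacing continuations or branches with congruent ones. The multiset $\mathrm{th}(P)$ of threads of $P$ is defined by
$$\mathrm{th}(0)=\emptyset\qquad \mathrm{th}(G)=\{0:G\}\qquad \mathrm{th}(P\mid Q)=\mathrm{th}(P)\uplus\mathrm{th}(Q)\qquad \mathrm{th}((\nu a)P)=\mathrm{th}(P[a:=c]),$$
and $\mathrm{th}(m:P)$ is $\mathrm{th}(P)$ with $m$ added to every time. Here $c$ is a new name, distinct from all names in use. The choice is immaterial, since all our notions are invariant under permutations of names. The next lemma, which does not involve types, is proved in Appendix A.1.

**Lemma 3 (Threads).** *If $Q\Rightarrow Q'$, there are a basic reduction $L\leadsto R$ and a multiset $M$ such that*
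$$\mathrm{th}(Q)=M\uplus\mathrm{th}(L),\qquad \mathrm{th}(Q')=M\uplus\mathrm{th}(R),\qquad \mathcal C(Q')\le\mathcal C(Q)\vee\mathcal C(R).$$
*Moreover, $\mathrm{th}(L)$ determines $R$ up to $\equiv$.*

## 3 Types with Usages

This section restates the system of [2] in lighter notation.

### 3.1 Indices

An *index* $I,J$ is either $\infty$ or a *finite index*. Finite indices are built from index variables and from function symbols interpreted over $\mathbb N$, which include constants, sum, maximum and truncated subtraction. These operations extend to $\infty$ as usual.

Judgements are made under a set $\varphi$ of index variables and a set $\Phi$ of constraints on them. A valuation $\rho:\varphi\to\mathbb N$ gives each index a value $I_\rho$. We write $\varphi;\Phi\vDash\gamma$ if $\gamma$ holds for every $\rho\vDash\Phi$. Side conditions on indices are understood in this sense, and we omit $\varphi;\Phi$ when it does not change.

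*Intervals* $A,B,K$ have the form $[I,J]$ with $I\le J$. The endpoints of $A$ are $A^-$ and $A^+$. Inclusion compares endpoints, and $+$ and $\sqcup$ are the endpointwise sum and maximum. A *capacity* $C,D$ is an interval or a single index $J$, which stands for $[-\infty,J]$. Define
$$\widehat J=[0,J]\qquad \widehat{[I,J]}=[I,J]\qquad A\oplus J=[0,A^-+J]\qquad A\oplus[I,J]=[A^++I,\ A^-+J].$$
Let $C;K$ be $[0,0]$ if $C=[\infty,\infty]$, and $[0,\widehat C^++K^+]$ otherwise.

Let $A_\rho$ and $C_\rho$ be the sets of (finite) integers lying in $A$ and $C$ under $\rho$. We use three facts.

- **(F1)** If $d\in A_\rho$ and $d'\in B_\rho$, then $d+d'\in(A+B)_\rho$ and $d\vee d'\in(A\sqcup B)_\rho$.
- **(F2)** If $r'-r\in C_\rho$, then $(r\vee r')-r\in\widehat C_\rho$. Also $C\neq[\infty,\infty]$, and hence $(r\vee r')+K^+_\rho\le r+(C;K)^+_\rho$.
- **(F3)** If $B\subseteq A\oplus C$ under $\rho$, $d\in A_\rho$ and $d'\in B_\rho$, then $d'-d\in C_\rho$.

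The first two are immediate. For (F3) with $C=[I,J]$, we have $d+I\le A^++I\le d'\le A^-+J\le d+J$ under $\rho$. For $C=J$ only the last two inequalities are needed.

### 3.2 Usages

Usages are given by
$$U,V ::= 0 \;\big|\; (U\mid V) \;\big|\; U+V \;\big|\; {!U} \;\big|\; \alpha^A_C.U \qquad\qquad \alpha\in\{\mathtt{In},\mathtt{Out}\}.$$
The prefix $\alpha^A_C$ promises that the action becomes ready at a time in $A$. It assumes that the partner's ready time, minus its own, lies in $C$.

The congruence $\equiv$ on usages is generated by the commutative monoid laws for $\mid$ and $0$, together with
$${!0}\equiv0\qquad {!U}\equiv{!U}\mid U\qquad {!(U\mid V)}\equiv{!U}\mid{!V}\qquad {!!U}\equiv{!U}.$$
The *delay* $\uparrow^A$ commutes with $0$, $\mid$, $+$ and $!$, and $\uparrow^A\alpha^B_C.U=\alpha^{A+B}_C.U$. For a capacity, $\uparrow^C$ means $\uparrow^{\widehat C}$.

Usages reduce by $U_1+U_2\longrightarrow U_j$ for $j=1,2$, and by
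$$\mathtt{In}^A_C.U\mid\mathtt{Out}^B_D.V\longrightarrow\begin{cases}\uparrow^{A\sqcup B}(U\mid V)&\text{if }\varphi;\Phi\vDash B\subseteq A\oplus C\ \wedge\ A\subseteq B\oplus D,\\ \mathtt{err}&\text{otherwise.}\end{cases}$$
Reduction is closed under $\equiv$ and parallel composition, where $\mathtt{err}\mid V$ is read as $\mathtt{err}$.

**Definition 4 (Reliability).** A usage is *reliable* under $\varphi;\Phi$ if no sequence of reductions leads from it to $\mathtt{err}$.

*Subusage* $\sqsubseteq$ is the least transitive relation that contains $\equiv$, is preserved by the usage constructors, and satisfies:

- **(S1)** $U\sqsubseteq0$;
- **(S2)** $U_1+U_2\sqsubseteq U_j$ for $j=1,2$;
- **(S3)** $\alpha^A_C.U\sqsubseteq\alpha^B_D.U$ if $B\subseteq A$ and $C\subseteq D$;
- **(S4)** $(\alpha^A_C.U)\mid{\uparrow^{A+\widehat C}V}\sqsubseteq\alpha^A_C.(U\mid V)$.

### 3.3 Type System

The types of integers, channels and servers are
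$$T,S ::= \mathsf{Nat}[I,J] \;\big|\; \mathtt{ch}(\tilde T)/U \;\big|\; \forall\tilde i.\mathtt{srv}^K(\tilde T)/U.$$
We say that an integer type has usage $0$. A type is reliable if its usage is. The operations $\uparrow^A$, $!$ and $\mid$ act on the usage of a type and leave integer types unchanged. The type $T\mid S$ is defined only if $T$ and $S$ agree apart from their usages. Subtyping has three rules:

- $\mathsf{Nat}[I,J]\sqsubseteq\mathsf{Nat}[I',J']$ if $I'\le I$ and $J\le J'$;
- $\mathtt{ch}(\tilde T)/U\sqsubseteq\mathtt{ch}(\tilde S)/V$ if $U\sqsubseteq V$ and $\tilde T\sqsubseteq\tilde S\sqsubseteq\tilde T$;
- $\forall\tilde i.\mathtt{srv}^K(\tilde T)/U\sqsubseteq\forall\tilde i.\mathtt{srv}^{K'}(\tilde S)/V$ if $U\sqsubseteq V$ and, under $\varphi,\tilde i;\Phi$, we have $\tilde T\sqsubseteq\tilde S\sqsubseteq\tilde T$ and $K=K'$.

The operations and subtyping extend pointwise to contexts. Expressions are typed by
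$$\frac{v:T\in\Gamma}{\Gamma\vdash v:T}\qquad\frac{}{\Gamma\vdash\mathtt 0:\mathsf{Nat}[0,0]}\qquad\frac{\Gamma\vdash e:\mathsf{Nat}[I,J]}{\Gamma\vdash\mathtt s(e):\mathsf{Nat}[I+1,J+1]}\qquad\frac{\Delta\vdash e:S\quad\Gamma\sqsubseteq\Delta\quad S\sqsubseteq T}{\Gamma\vdash e:T}.$$

Process judgements have the form $\varphi;\Phi;\Gamma\vdash P\triangleleft K$. In the rules, $\chi$ abbreviates $\mathtt{ch}(\tilde T)$, $\xi$ abbreviates $\forall\tilde i.\mathtt{srv}^K(\tilde T)$, and $\tilde I$ are finite indices.
$$\text{(zero)}\ \frac{}{\Gamma\vdash0\triangleleft[0,0]}\qquad \text{(par)}\ \frac{\Gamma\vdash P\triangleleft K_1\quad\Delta\vdash Q\triangleleft K_2}{\Gamma\mid\Delta\vdash P\mid Q\triangleleft K_1\sqcup K_2}$$
$$\text{(tick)}\ \frac{\Gamma\vdash P\triangleleft K}{\uparrow^{[1,1]}\Gamma\vdash\mathtt{tick}.P\triangleleft K+[1,1]}\qquad \text{(ann)}\ \frac{\Gamma\vdash P\triangleleft K}{\uparrow^{[m,m]}\Gamma\vdash m:P\triangleleft K+[m,m]}$$
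$$\text{(nu)}\ \frac{\Gamma,a:T\vdash P\triangleleft K\quad T\text{ reliable}}{\Gamma\vdash(\nu a)P\triangleleft K}\qquad \text{(sub)}\ \frac{\Delta\vdash P\triangleleft K\quad\Gamma\sqsubseteq\Delta\quad K\subseteq K'}{\Gamma\vdash P\triangleleft K'}$$
$$\text{(if)}\ \frac{\Gamma\vdash e:\mathsf{Nat}[I,J]\qquad\varphi;\Phi,I\le0;\Gamma\vdash P\triangleleft K\qquad\varphi;\Phi,J\ge1;\Gamma,x:\mathsf{Nat}[I-1,J-1]\vdash Q\triangleleft K}{\Gamma\vdash\mathtt{match}\ e\ \{\mathtt 0\mapsto P;\ \mathtt s(x)\mapsto Q\}\triangleleft K}$$
$$\text{(ich)}\ \frac{\Gamma,a:\chi/U,\tilde v:\tilde T\vdash P\triangleleft K_1}{\uparrow^C\Gamma,\ a:\chi/\mathtt{In}^{[0,0]}_C.U\vdash a(\tilde v).P\triangleleft C;K_1}$$
$$\text{(och)}\ \frac{\Delta',b:\chi/V'\vdash\tilde e:\tilde T\qquad\Delta,b:\chi/V\vdash Q\triangleleft K_2}{\uparrow^D(\Delta\mid\Delta'),\ b:\chi/\mathtt{Out}^{[0,0]}_D.(V'\mid V)\vdash\overline b\langle\tilde e\rangle.Q\triangleleft D;K_2}$$
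$$\text{(iserv)}\ \frac{\varphi,\tilde i;\Phi;\Gamma,a:\xi/U,\tilde v:\tilde T\vdash P\triangleleft K}{\uparrow^C{!\Gamma},\ a:\xi/{!(\mathtt{In}^{[0,0]}_C.U)}\vdash{!a(\tilde v).P}\triangleleft[0,0]}$$
$$\text{(oserv)}\ \frac{\Delta',b:\xi/V'\vdash\tilde e:\tilde T\{\tilde I/\tilde i\}\qquad\Delta,b:\xi/V\vdash Q\triangleleft K_2}{\uparrow^D(\Delta\mid\Delta'),\ b:\xi/\mathtt{Out}^{[0,0]}_D.(V'\mid V)\vdash\overline b\langle\tilde e\rangle.Q\triangleleft D;(K_2\sqcup K\{\tilde I/\tilde i\})}$$

**Remark 5 (Conventions).** We spell out three conventions that are implicit in [2].

- Contexts give integer types to integer variables, and channel or server types to names.
- The binder $\forall\tilde i$ covers only $K$ and $\tilde T$, and $\tilde i$ is chosen outside $\varphi$. Thus in (iserv) it is not free in $\Phi$, $\Gamma$ or $U$.
- Tuples split the context: $\Gamma\vdash\tilde e:\tilde T$ means that $\Gamma\sqsubseteq\Gamma_1\mid\dots\mid\Gamma_n$ with $\Gamma_j\vdash e_j:T_j$, and it always holds for the empty tuple. The theorem is false without this splitting (Example 20).

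## 4 A Model of Types with Usages

### 4.1 Histories

**Definition 6 (Histories).** An *event* is a tuple $(k,\alpha,r,r')$ with a *stamp* $k\in\mathbb Z$, a polarity $\alpha\in\{\mathtt{In},\mathtt{Out}\}$ and times $r,r'\in\mathbb N$. A *history* is a finite multiset of events and of copies of an error mark $\bot$. It is *after $k$* if all its events have stamps greater than $k$. It is *matched* if its events can be partitioned into pairs
$$\{(k,\mathtt{In},r,r'),\ (k,\mathtt{Out},r',r)\}.$$
A *behaviour* is a set of histories that contains $\emptyset$. It is *safe* if none of its matched histories contains $\bot$.

An event describes an action that became ready at time $r$ and met a partner ready at time $r'$. Stamps record causal order, which times cannot do because communication takes no time. Clearly, **a behaviour included in a safe one is safe**.

Let $\mathbf 1=\{\emptyset\}$, let $\mathcal X\otimes\mathcal Y=\{X\uplus Y:X\in\mathcal X,\ Y\in\mathcal Y\}$, and let $\mathcal X^*$ be the closure of $\mathcal X$ under $\uplus$. The product is associative, commutative and monotone, with unit $\mathbf 1$. Since behaviours contain $\emptyset$, we have $\mathcal X\subseteq\mathcal X\otimes\mathcal Y$ and
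$$\mathbf 1^*=\mathbf 1\qquad\mathcal X^*=\mathcal X^*\otimes\mathcal X\qquad(\mathcal X\otimes\mathcal Y)^*=\mathcal X^*\otimes\mathcal Y^*\qquad\mathcal X^{**}=\mathcal X^*.\tag{1}$$

**Definition 7 (Meaning of Usages).** The behaviour $⟦U⟧_{\rho,t}$ of $U$ under $\rho$, started at time $t\in\mathbb N$, is defined by recursion on $U$. Omitting $\rho$,
$$⟦0⟧_t=\mathbf 1\qquad ⟦U\mid V⟧_t=⟦U⟧_t\otimes⟦V⟧_t\qquad ⟦U+V⟧_t=⟦U⟧_t\cup⟦V⟧_t\qquad ⟦{!U}⟧_t=⟦U⟧_t^*.$$
The behaviour $⟦\alpha^A_C.U⟧_t$ consists of $\emptyset$ and of all histories $\{(k,\alpha,r,r')\}\uplus Y$ such that
$$r-t\in A_\rho,\qquad Y\text{ is after }k,\qquad\text{and}\qquad r'-r\in C_\rho\ \text{ implies }\ Y\in⟦U⟧_{r\vee r'}.$$
We call the displayed event the *head* and $Y$ the *tail*.

So when the partner violates the capacity, the tail may be any history after $k$, and in particular it may contain $\bot$.

### 4.2 Subusage and Reliability

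In the next three lemmas, judgements are under $\varphi;\Phi$, the valuation $\rho\vDash\Phi$ is fixed, and $t\in\mathbb N$ is arbitrary.

**Lemma 8 (Delay).** *If $d\in A_\rho$, then $⟦U⟧_{t+d}\subseteq⟦\uparrow^AU⟧_t$.*

*Proof.* By induction on $U$. For a prefix $\alpha^B_C$, the condition $r-(t+d)\in B_\rho$ implies $r-t\in(A+B)_\rho$ by (F1), and the conditions on the tail do not involve $t$. The other cases follow by monotonicity. ∎

**Lemma 9 (Subusage).** *If $U\sqsubseteq V$, then $⟦V⟧_t\subseteq⟦U⟧_t$.*

*Proof.* Inclusion is transitive and all constructors have monotone interpretations, so it suffices to check the generators. The axioms of $\equiv$ are the monoid laws for $\otimes$ and the equations (1). Rules (S1) and (S2) are immediate. In (S3), the right-hand side allows fewer values of $r$ and constrains the tail for more values of $r'$.

For (S4), take a history of $⟦\alpha^A_C.(U\mid V)⟧_t$ with head $\varepsilon=(k,\alpha,r,r')$ and tail $Y$. If $r'-r\notin C_\rho$, it already belongs to $⟦\alpha^A_C.U⟧_t$. Otherwise $Y=Y_1\uplus Y_2$ with $Y_1\in⟦U⟧_{r\vee r'}$ and $Y_2\in⟦V⟧_{r\vee r'}$. Then $\{\varepsilon\}\uplus Y_1\in⟦\alpha^A_C.U⟧_t$. By (F1) and (F2) we have $(r\vee r')-t\in(A+\widehat C)_\rho$, so $Y_2\in⟦\uparrow^{A+\widehat C}V⟧_t$ by Lemma 8. ∎

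**Lemma 10 (Reliability).** *If $U$ is reliable, then $⟦U⟧_t$ is safe.*

*Proof.* We first note that any $X\in⟦U⟧_t$ can be decomposed as follows. Using $\equiv$ and reductions of choices, $U$ rewrites to some $U_1\mid\dots\mid U_p\mid W$, where each $U_j$ starts with a prefix and
$$X=X_1\uplus\dots\uplus X_p,\qquad\emptyset\ne X_j\in⟦U_j⟧_t.$$
This follows by induction on $U$. For $0$ or a prefix, take $p\le1$. For a parallel composition, join the two decompositions. For a choice, reduce to a summand that contains $X$. For $!V$, unfold as many copies of $V$ as $X$ uses and decompose each.

Now let $U$ be reliable and let $X\in⟦U⟧_t$ be matched. We show $\bot\notin X$ by induction on the size of $X$, for all such $U$. Suppose $X\neq\emptyset$ and decompose it as above. The rewritten usage is still reliable.

Each $X_j$ has a head, and the events in its tail have larger stamps. So $X$ contains events, and those with the least stamp are all heads. Since $X$ is matched, two of these form a pair $(k,\mathtt{In},r,r')$, $(k,\mathtt{Out},r',r)$. Say they are the heads of $X_1$ and $X_2$, with
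$$U_1=\mathtt{In}^A_C.V_1,\qquad U_2=\mathtt{Out}^B_D.V_2,\qquad r-t\in A_\rho,\qquad r'-t\in B_\rho.$$
Reliability gives $B\subseteq A\oplus C$ and $A\subseteq B\oplus D$. By (F3), $r'-r\in C_\rho$ and $r-r'\in D_\rho$. Hence the union of the two tails lies in $⟦V_1\mid V_2⟧_{r\vee r'}$, which is included in $⟦\uparrow^{A\sqcup B}(V_1\mid V_2)⟧_t$ by (F1) and Lemma 8.

Removing the pair from $X$ therefore leaves a matched history of the reduct
$$\uparrow^{A\sqcup B}(V_1\mid V_2)\mid U_3\mid\dots\mid U_p\mid W.$$
This reduct is reliable, so the induction hypothesis gives $\bot\notin X$. ∎

The last lemma shows that safety survives a communication. The two parties may use different valuations.

**Lemma 11 (Communication).** *Let $\mathcal Z$ be a behaviour. If*
$$⟦\mathtt{In}^{[0,0]}_C.U⟧_{\rho,r}\otimes⟦\mathtt{Out}^{[0,0]}_D.V⟧_{\rho',r'}\otimes\mathcal Z$$
*is safe, then $r'-r\in C_\rho$, $r-r'\in D_{\rho'}$, and $⟦U⟧_{\rho,r\vee r'}\otimes⟦V⟧_{\rho',r\vee r'}\otimes\mathcal Z$ is safe.*

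*Proof.* Let $\varepsilon_k=(k,\mathtt{In},r,r')$ and $\bar\varepsilon_k=(k,\mathtt{Out},r',r)$. The first two factors contain $\{\varepsilon_0\}$ and $\{\bar\varepsilon_0\}$ respectively. If either capacity were violated, the corresponding factor would also allow the tail $\{\bot\}$. The product would then contain the matched history $\{\varepsilon_0,\bar\varepsilon_0,\bot\}$, which is impossible.

Let $X$ be a matched history of the second product, and choose $k$ below all its stamps. Then $\{\varepsilon_k,\bar\varepsilon_k\}\uplus X$ is a matched history of the first product, so $\bot\notin X$. ∎

### 4.3 Types and Contexts

**Definition 12 (Meaning of Types).** The meaning of a type $T$ with usage $U$ is the pair $⟦T⟧_\rho=\big(\mathrm{sort}_\rho(T),\ (⟦U⟧_{\rho,t})_{t\in\mathbb N}\big)$, where, by recursion on $T$,
$$\begin{aligned}
\mathrm{sort}_\rho(\mathsf{Nat}[I,J])&=\{\mathtt s^n(\mathtt 0):I_\rho\le n\le J_\rho\}\cup\{\mathtt s^n(x):n\le J_\rho,\ x\text{ an integer variable}\},\\
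\mathrm{sort}_\rho(\mathtt{ch}(\tilde T)/U)&=\big(\mathtt{ch},\ ⟦\tilde T⟧_\rho\big),\\
\mathrm{sort}_\rho(\forall\tilde i.\mathtt{srv}^K(\tilde T)/U)&=\big(\mathtt{srv},\ \tilde n\mapsto(⟦\tilde T⟧_{\rho[\tilde i:=\tilde n]},\ K^+_{\rho[\tilde i:=\tilde n]})\big).
\end{aligned}$$

The terms $\mathtt s^n(x)$ are included to handle open processes. Indices enter only through their values, so substituting finite indices for index variables has the same effect as updating $\rho$.

A *sorting* $\Sigma$ is a finite map from names to channel and server sorts. Given $\Sigma$ and $\rho$, an expression $w$ *fits* an integer type $T$ if $w\in\mathrm{sort}_\rho(T)$. It fits any other type $T$ if it is a name and $\Sigma(w)=\mathrm{sort}_\rho(T)$. A substitution $\sigma$ fits $\Gamma$ if $\sigma(v)$ fits $\Gamma(v)$ for every $v$ in $\Gamma$.

A *resource* is a map from names to behaviours. Products, inclusion and safety of resources are defined name by name. If $w$ fits a type $T$ with usage $U$, the resource $⟦w:T⟧_{\rho,t}$ is $⟦U⟧_{\rho,t}$ at $w$, when $w$ is a name, and $\mathbf 1$ everywhere else. Both this resource and the relation "fits" depend on $T$ and $\rho$ only through $⟦T⟧_\rho$. For tuples we take products, and for contexts we put
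$$⟦\Gamma⟧_{\rho,\sigma,t}=\bigotimes_{v:T\in\Gamma}⟦\sigma(v):T⟧_{\rho,t}.$$
The substitution $\sigma$ need not be injective. The following consequences of the definitions are checked in Appendix A.2.

**Lemma 13 (Contexts and Expressions).** *Let $\rho\vDash\Phi$ and let $\sigma$ fit $\Gamma$. We omit the subscripts $\rho,\sigma$.*

1. *The operations $\mid$, $!$ and $\uparrow^A$ do not change sorts. Moreover, $⟦\Gamma\mid\Delta⟧_t=⟦\Gamma⟧_t\otimes⟦\Delta⟧_t$, $⟦{!\Gamma}⟧_t=⟦{!\Gamma}⟧_t\otimes⟦\Gamma⟧_t$, and $⟦\Gamma⟧_{t+d}\subseteq⟦\uparrow^A\Gamma⟧_t$ for $d\in A_\rho$.*
2. *If $\Gamma\sqsubseteq\Delta$, then $\sigma$ fits $\Delta$ and $⟦\Delta⟧_t\subseteq⟦\Gamma⟧_t$.*
3. *If $\Gamma\vdash\tilde e:\tilde T$, then $\tilde e\sigma$ fits $\tilde T$ and $⟦\tilde e\sigma:\tilde T⟧_t\subseteq⟦\Gamma⟧_t$.*
4. *Let $\Gamma\vdash e:\mathsf{Nat}[I,J]$. If $e\sigma=\mathtt 0$, then $\rho\vDash I\le0$. If $e\sigma=\mathtt s(w)$, then $\rho\vDash J\ge1$ and $w$ fits $\mathsf{Nat}[I-1,J-1]$.*

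## 5 Soundness and Examples

### 5.1 Preservation and Soundness

Given a sorting, a *closure* is a tuple $(t,\pi,\rho,\sigma)$, where $t\in\mathbb N$, $\pi$ derives $\varphi;\Phi;\Gamma\vdash P\triangleleft K$, $\rho\vDash\Phi$, and $\sigma$ fits $\Gamma$ under $\rho$. Its *process* is $t:P\sigma$, its *resource* is $⟦\Gamma⟧_{\rho,\sigma,t}$, and its *deadline* is $t+K^+_\rho$. Every closure satisfies
$$\mathcal C(t:P\sigma)\le t+K^+_\rho.\tag{2}$$
Indeed, $\mathcal C(P\sigma)=\mathcal C(P)\le K^+_\rho$ by induction on $\pi$. Rules (par), (ann) and (nu) follow the clauses of $\mathcal C$, rule (sub) can only increase $K^+$, and the other rules type processes with $\mathcal C=0$.

**Definition 14 (Certified Processes).** Let $N\in\mathbb N\cup\{\infty\}$. A process $Q$ is *$N$-certified* if $\mathcal C(Q)\le N$ and there are a sorting and a finite multiset of closures such that:

- **(i)** the threads of their processes together form $\mathrm{th}(Q)$;
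- **(ii)** all their deadlines are at most $N$;
- **(iii)** the product of their resources is safe.

**Theorem 15 (Preservation).** *If $Q$ is $N$-certified and $Q\Rightarrow Q'$, then $Q'$ is $N$-certified.*

The proof, in Appendix A.3, only ever moves a closure from the conclusion of a typing rule to its premises. We can now prove the main theorem of [2].

**Theorem 16 (Soundness).** *Let $P$ be an annotated process with $\varphi;\Phi;\Gamma\vdash P\triangleleft[I,J]$.*

1. *If all types in $\Gamma$ are reliable, then $\varphi;\Phi\vDash\mathrm{span}(P)\le J$.*
2. *If $\Gamma$ contains no integer variable, then $\varphi;\Phi\vDash I\le\mathrm{span}(P)$.*

*Proof.* Let $\pi$ be the derivation and fix $\rho\vDash\Phi$. Put $\Sigma(a)=\mathrm{sort}_\rho(\Gamma(a))$ for the names $a$ of $\Gamma$. The identity substitution fits $\Gamma$, so $(0,\pi,\rho,\mathrm{id})$ is a closure.

*Upper bound.* The deadline of this closure is $J_\rho$, and its resource is safe by Lemma 10. Together with (2), this shows that $P$ is $J_\rho$-certified. By Theorem 15 so is every reduct $Q$ of $P$, and hence $\mathcal C(Q)\le J_\rho$.

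*Lower bound.* We show that $K^-_\rho\le\mathrm{span}(P\sigma)$ for every closure, over any sorting, whose substitution maps all integer variables to numerals. This applies to the closure above. The proof is by induction on the derivation.

- Rule (zero) and the four input and output rules have $K^-=0$.
- Rule (sub) can only decrease $K^-$, and $\sigma$ fits the premise by Lemma 13(2).
- For (par), (ann) and (tick), use $\mathrm{span}(P\mid Q)\ge\mathrm{span}(P)\vee\mathrm{span}(Q)$, $\mathrm{span}(m:P)\ge m+\mathrm{span}(P)$ and $\mathtt{tick}.P\Rightarrow1:P$.
- For (nu), extend $\Sigma$ and $\sigma$ with a new name and use $\mathrm{span}((\nu a)P)\ge\mathrm{span}(P)$.
- For (if), $e\sigma$ is a numeral, so the process reduces to one of its branches. By Lemma 13(4), the induction hypothesis applies to that branch. ∎

### 5.2 Examples

**Example 17 (Semaphore).** Let $W=\mathtt{In}^{[1,1]}_1.\mathtt{Out}^{[1,1]}_0$. In [2], the channel of Example 2 receives the usage $\mathtt{Out}^{[0,0]}_{[1,1]}\mid W\mid W$. The run of that example corresponds to the matched history
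$$\{(1,\mathtt{Out},0,1)\}\ \uplus\ \{(1,\mathtt{In},1,0),(2,\mathtt{Out},2,1)\}\ \uplus\ \{(2,\mathtt{In},1,2)\},$$
with one part for each component. If we add a third copy of $W$, we can extend the last part by $(3,\mathtt{Out},3,1)$ and add the part $\{(3,\mathtt{In},1,3),\bot\}$. The mark is allowed because the third input waits for two units, while its capacity is $1$. The enlarged usage is thus unsafe, and so unreliable by Lemma 10.

**Example 18 (Stamps).** The usage $\mathtt{In}^{[0,0]}_0.\mathtt{Out}^{[0,0]}_{[1,1]}$ is reliable, since it cannot reduce. Without the requirement that a tail come after its head, it would allow the matched history $\{(k,\mathtt{In},0,0),(k,\mathtt{Out},0,0),\bot\}$, in which an input meets its own continuation. So Lemma 10 needs the stamps.

**Example 19 (Aliasing).** The process $a(c).c().b()\mid\overline a\langle b\rangle$ reduces to $b().b()$, and [2] uses (S4) to retype this reduct. We keep the derivation for $c().b()$ and set $\sigma(c)=\sigma(b)=b$, so that two factors of the resource act on the same name. Subusage enters our argument only through Lemma 9. Theorem 16 therefore holds for any subusage relation satisfying that lemma, with or without (S4).

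**Example 20 (Tuples).** Let $Q_b=b().\mathtt{tick}.\overline b\langle\rangle$. The process
$$a(b_1,b_2).(Q_{b_1}\mid Q_{b_2})\mid\overline a\langle b,b\rangle\mid\overline b\langle\rangle$$
has span 2. If both components of $\langle b,b\rangle$ could be typed in one unsplit context, a single copy of $\mathtt{In}^{[0,0]}_0.\mathtt{Out}^{[1,1]}_0$ would cover both. We would then derive the bound $[0,1]$ with reliable types.

## 6 Related Work

The type system and Theorem 16 are due to Baillot, Ghyselen and Kobayashi [2], who build on [1] and on usages for deadlock-freedom and lock-freedom [14, 10]. Their proof, in the style of Wright and Felleisen [16], is the only earlier one that we know. It yields more in one respect, since it shows that reducts are typable.

The two proofs compare as follows. Lemma 9 replaces the simulation argument and its normal forms. The one-sided inclusion of Lemma 8 is all we need about delays, because Lemma 10 holds at every starting time. Closures remove weakening, strengthening and both substitution lemmas, and the untyped Lemma 3 replaces invariance of typing under congruence. Inequality (2) and the idea behind the lower bound, which is to run the unguarded ticks and matches, already appear in [2].

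Interpreting behavioural types as sets of executions is an established idea. Igarashi and Kobayashi [8] read usages of resources as sets of traces, and Kobayashi, Suenaga and Wischik [11] carry resource usage analysis over to the π-calculus. Closest to our algebra are the mailbox types of de'Liguoro and Padovani [4], whose patterns denote sets of multisets and are compared by inclusion. Allowing arbitrary behaviour after a broken assumption comes from rely-guarantee reasoning [9] and from Dill's trace theory [5], and our stamps are logical clocks in the sense of Lamport [12]. What we add is a combination of these devices that validates interval obligations, capacities and rule (S4).

Multisets of threads go back to the chemical abstract machine [3] and to Engelfriet's semantics [7], and environments for π-calculus threads appear in Turner's abstract machine [15]. An invariant on the product of the resources of all threads is standard in concurrent separation logic [6]. Moine, Westrick and Tassarotti [13] have recently used such a logic to bound work and span. They treat fork-join programs with shared state rather than channels with usages.

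## 7 Conclusion

We have proved the soundness of sized types with usages from a model in which subusage is inclusion and reliability implies safety. The proof never transforms a typing derivation. It also gives a simple test for extensions of the system: a new subusage rule is sound as soon as it is an inclusion of behaviours. It would be interesting to see whether the same method shortens the proofs for usage systems that guarantee deadlock-freedom, where actions must also be shown to occur.

## Appendix A: Proofs

### A.1 Proof of Lemma 3 (Threads)

Congruent processes have the same threads and the same local complexity. For each axiom of $\equiv$ this is read off the definitions. It is preserved by $\mid$, $\nu$ and annotation because $\mathrm{th}$ and $\mathcal C$ are compositional, and under a guard by our identification of threads.

We now argue by induction on the derivation of $Q\Rightarrow Q'$. For a basic reduction, take $M=\emptyset$. A parallel context adds its threads to $M$. A restriction only renames a name, and the rule for $\equiv$ changes nothing. An annotation $m$ adds $m$ to all times and local complexities, and shifting a basic reduction by $m$ gives a basic reduction, up to $\equiv$.

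The last claim holds because $\equiv$ is a congruence closed under substitution. ∎

### A.2 Proof of Lemma 13 (Contexts and Expressions)

(1) Sorts ignore the outermost usage. The three relations follow, factor by factor, from Definition 7, the equations (1) and Lemma 8.

(2) Let $T\sqsubseteq S$ have usages $U$ and $V$. Then $⟦V⟧_t\subseteq⟦U⟧_t$ by Lemma 9. We claim that $\mathrm{sort}_\rho(T)\subseteq\mathrm{sort}_\rho(S)$ for integer types, and that the sorts are equal for other types. The integer case is clear. In the other cases, by induction on the derivation, the premises $\tilde T\sqsubseteq\tilde S\sqsubseteq\tilde T$ give $⟦\tilde T⟧=⟦\tilde S⟧$. For servers this holds under every $\rho[\tilde i:=\tilde n]$, as does $K=K'$. This proves the claim.

Consequently, any $w$ that fits $T$ also fits $S$, and $⟦w:S⟧_t\subseteq⟦w:T⟧_t$. Apply this to each variable of $\Gamma$.

(3) For a single expression, use induction on its derivation. The resource of a variable is a factor of $⟦\Gamma⟧_t$, and so is included in it. The expressions $\mathtt 0$ and $\mathtt s(e)\sigma$ fit their types by Definition 12, and their resource is $\mathbf 1$. Subsumption follows from (2) and the consequence just stated. Tuples follow from (1) and (2).

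(4) By (3), $e\sigma\in\mathrm{sort}_\rho(\mathsf{Nat}[I,J])$. Both claims are then read off Definition 12. ∎

### A.3 Proof of Theorem 15 (Preservation)

Fix a sorting $\Sigma$ and closures that certify $Q$. Conditions (ii) and (iii) are preserved when a closure is replaced by closures whose deadlines are no later and whose combined resource is included in its own.

**Splitting into threads.** As long as the derivation of some closure $(t,\pi,\rho,\sigma)$ ends with one of the following rules, we proceed as indicated.

- (zero): delete the closure.
- (par): pass to the two premises, by Lemma 13(1).
- (sub): pass to the premise, by Lemma 13(2).
- (ann): pass to the premise at time $t+m$, by Lemma 13(1).
- (nu): take a new name $c$, set $\Sigma(c)=\mathrm{sort}_\rho(T)$, and pass to the premise with $\sigma[a:=c]$. The total resource changes only at $c$. There it was $\mathbf 1$ and becomes the behaviour of a reliable usage, which is safe by Lemma 10.

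Each operation preserves (i)–(iii) and decreases the total size of the derivations. We may thus assume that the process of every closure is a single thread, and that its derivation ends with a rule for its guard.

**Performing the reduction.** Take $L\leadsto R$ from Lemma 3. The threads of $L$ are the processes of one or two closures, and we may compute $R$ from these. It suffices to replace them, preserving (ii) and (iii), by closures whose processes compose to $R$ up to $\equiv$. Then (i) holds for $Q'$. Moreover $\mathcal C(R)\le N$ by (2), so $\mathcal C(Q')\le N$. There are four cases.

**Case tick.** Pass to the premise at time $t+1$, by Lemma 13(1).

**Case match.** Pass to the premise for the selected branch, extending $\sigma$ by $x:=w$ if $e\sigma=\mathtt s(w)$. This is a closure by Lemma 13(4). Its resource and deadline are unchanged.

**Case communication on a channel $c$.** The receiver $(r,\pi_1,\rho_1,\sigma_1)$ ends with (ich), so $\Sigma(c)$ is a channel sort. Hence the sender $(r',\pi_2,\rho_2,\sigma_2)$ ends with (och). We use the notation of these two rules, writing $\chi'=\mathtt{ch}(\tilde S)$ for the sender's type and $Q_2$ for its continuation. Thus $\sigma_1(a)=\sigma_2(b)=c$. Put $t=r\vee r'$, and let a superscript $j$ mean "under $\rho_j,\sigma_j$". The total resource has the form
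$$\mathcal R\otimes⟦\uparrow^C\Gamma,\ a:\chi/\mathtt{In}^{[0,0]}_C.U⟧^1_r\otimes⟦\uparrow^D(\Delta\mid\Delta'),\ b:\chi'/\mathtt{Out}^{[0,0]}_D.(V'\mid V)⟧^2_{r'}.\tag{3}$$

Apply Lemma 11 at the name $c$. It gives $r'-r\in C_{\rho_1}$ and $r-r'\in D_{\rho_2}$. It also shows that (3) stays safe when the two prefixed usages are replaced by their continuations, started at time $t$. By (F2) and Lemma 13(1),
$$⟦\Gamma⟧^1_t\subseteq⟦\uparrow^C\Gamma⟧^1_r\qquad\text{and}\qquad⟦\Delta\mid\Delta'⟧^2_t\subseteq⟦\uparrow^D(\Delta\mid\Delta')⟧^2_{r'}.$$
So the following resource is safe:
$$\mathcal R\otimes⟦\Gamma,\ a:\chi/U⟧^1_t\otimes⟦\Delta',\ b:\chi'/V'⟧^2_t\otimes⟦\Delta,\ b:\chi'/V⟧^2_t.\tag{4}$$

The types of $a$ and $b$ both have sort $\Sigma(c)$, so $⟦\tilde T⟧_{\rho_1}=⟦\tilde S⟧_{\rho_2}$. Let $\tilde w=\tilde e\sigma_2$. By Lemma 13(3), $\tilde w$ fits $\tilde T$ under $\rho_1$, and the third factor of (4) includes $⟦\tilde w:\tilde T⟧_{\rho_1,t}$.

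Let $\pi_1'$ and $\pi_2'$ be the subderivations for the continuations $P$ and $Q_2$. Replace the receiver and the sender by
$$(t,\ \pi_1',\ \rho_1,\ \sigma_1[\tilde v:=\tilde w])\qquad\text{and}\qquad(t,\ \pi_2',\ \rho_2,\ \sigma_2).$$
Their processes compose to $R$. The resource of the first is included in the product of the second and third factors of (4), and the resource of the second is the fourth factor. This gives (iii). By (F2), their deadlines are no later than those of the receiver and the sender respectively, which gives (ii).

**Case call to a server $c$.** Now the rules are (iserv) and (oserv), with types $\xi=\forall\tilde i.\mathtt{srv}^K(\tilde T)$ for the receiver and $\xi'=\forall\tilde i.\mathtt{srv}^{K'}(\tilde S)$ for the sender. We keep the receiver's closure. Its context is
$${!\big(\uparrow^C\Gamma,\ a:\xi/\mathtt{In}^{[0,0]}_C.U\big)}.$$
By Lemma 13(1), the total resource again has the form (3), with $\xi,\xi'$ in place of $\chi,\chi'$ and with the receiver's closure counted in $\mathcal R$. So (4) is safe, as before.

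Let $\tilde I$ be the indices chosen in (oserv), let $\tilde n=\tilde I_{\rho_2}$, and let $\rho_1'=\rho_1[\tilde i:=\tilde n]$. Evaluating the common sort $\Sigma(c)$ at $\tilde n$ gives
$$⟦\tilde T⟧_{\rho_1'}=⟦\tilde S\{\tilde I/\tilde i\}⟧_{\rho_2}\qquad\text{and}\qquad K^+_{\rho_1'}=(K'\{\tilde I/\tilde i\})^+_{\rho_2}.$$
By Remark 5, $\rho_1'$ satisfies the receiver's constraints and gives $\Gamma,\ a:\xi/U$ the same meaning as $\rho_1$ does.

Replace the sender by the same two closures as in the previous case, with $\rho_1'$ in place of $\rho_1$. Together with the receiver, their processes compose to $R$. The first equality gives (iii) as before. By the second equality and (F2), both new deadlines are at most
$$r'+\big(D;(K_2\sqcup K'\{\tilde I/\tilde i\})\big)^+_{\rho_2},$$
which is the deadline of the sender. This gives (ii) and completes the proof. ∎
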